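# The Fiedler Value of Cubic Graphs: Sparse Eigenvalue Problems and Second Eigenvalue Multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of computing the Fiedler value of a graph, its second smallest Laplacian eigenvalue, to within error $\varepsilon$. Laplacian linear systems can be solved in nearly linear time with a factor $\log(1/\varepsilon)$, but the known nearly linear time methods for the Fiedler value pay a power of $1/\varepsilon$. We show that the Fiedler value is as hard as the top eigenvalue of an arbitrary sparse symmetric matrix, even for unweighted 3-regular graphs. For matrices with $n^{o(1)}$ nonzero entries per row, the reduction preserves both size and accuracy up to factors $n^{o(1)}\operatorname{polylog}(1/\varepsilon)$.

The construction also gives connected 3-regular graphs on $N$ vertices whose second eigenvalue has multiplicity $N^{1-o(1)}$. This determines the exponent in a question of Jiang, Tidor, Yao, Zhang and Zhao. The best earlier lower bound known to us, for any bounded degree, is of order $\sqrt{N/\log N}$.

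## 1 Introduction

An eigenvalue algorithm whose cost is polynomial in $\log(1/\varepsilon)$ can deliver as many digits as one asks for. Louis and Vempala [LV16] gave such an algorithm for the top eigenvalue of a dense symmetric matrix, with bit complexity $\tilde O(n^\omega\log^2(\|A\|_F/\varepsilon))$. They remarked that the faster methods available for Laplacians still depend polynomially on $1/\varepsilon$. This paper asks whether that dependence can be removed.

**Laplacian Eigenvalues.** Let $0=\mu_1\le\mu_2\le\dots$ be the Laplacian eigenvalues of a graph $G$. The *Fiedler value* $\mu_2(G)$ governs expansion and mixing. For a cubic (3-regular) graph, $3-\mu_2$ is the top nontrivial adjacency eigenvalue. With $m$ edges, Spielman and Teng [ST14] approximate $\mu_2$ to relative error $\varepsilon$ in time $\tilde O(m/\varepsilon)$. The Lanczos method attains additive error $\varepsilon$ on bounded degree graphs with $\tilde O(m/\sqrt\varepsilon)$ operations [KW92], as it does on any sparse matrix of bounded norm.

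There were two reasons to hope for more. First, the Perron eigenvalue of a nonnegative matrix can be found in nearly linear time with polylogarithmic dependence on $1/\varepsilon$ [AJSS19]. Second, a connected graph of bounded degree has only $o(N)$ eigenvalues at or very near its second one [JTYZZ21], which suggests that there is little room to hide a hard problem there. We show that there is room for all of them.

**Computational Model.** Time means bit operations on a random access machine. Randomized algorithms may fail with small constant probability. A matrix is *$d$-sparse* if each row has at most $d$ nonzero entries. Logarithms are binary, and
$$\mathcal E(n):=2^{\sqrt{\log n\,\log\log n}}=n^{o(1)}.$$

### 1.1 Our results

**Theorem 1.1.** There are a constant $C$ and a randomized algorithm with the following property. Let $M\in[-1,1]^{n\times n}$ be symmetric and $d$-sparse, let $\varepsilon\in(0,1/2]$, and put $\Gamma=(d\log(1/\varepsilon)\,\mathcal E(n))^C$. In time $O(n\Gamma)$ the algorithm outputs a connected simple cubic graph $G$ with at most $n\Gamma$ vertices and $\mu_2(G)\ge1/\Gamma$. It also specifies a threshold $\theta$, of which $b$ bits can be computed in time $\operatorname{poly}(b,\log\Gamma)$. They satisfy:

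1. If $M\succeq0$, then $\mu_2(G)\ge\theta$.
2. If $\lambda_{\min}(M)\le-\varepsilon$, then $\mu_2(G)\le\theta-\varepsilon/\Gamma$ with probability $1-O(1/n)$.
3. From any $y\perp\mathbf 1$ with $y^TL_Gy<\theta\|y\|^2$, one obtains $x$ with $x^TMx<0$ in $O(n\Gamma)$ arithmetic operations.

So any improvement on the Lanczos method for cubic graphs, in the exponent of $N$ or of $1/\varepsilon$, carries over to general sparse matrices.

**Corollary 1.2.** Let $\alpha\ge1$ and $\beta\ge0$. Suppose the Fiedler value of connected cubic $N$-vertex graphs can be found to within $\varepsilon$ in time $N^{\alpha+o(1)}\varepsilon^{-\beta}\operatorname{polylog}(1/\varepsilon)$.

1. The top eigenvalue of every $n^{o(1)}$-sparse symmetric matrix in $[-1,1]^{n\times n}$ can then be found to within $\varepsilon$ in time $n^{\alpha+o(1)}\varepsilon^{-\beta}\operatorname{polylog}(1/\varepsilon)$.
2. If $\beta=0$, then time $m^{\alpha+o(1)}\operatorname{polylog}(1/\varepsilon)$ suffices for every symmetric matrix in $[-1,1]^{n\times n}$ with at most $m$ nonzero entries, $m\ge n$. Conversely, such an algorithm gives the supposed one with $\beta=0$.
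3. Suppose $\beta=0$ and the algorithm also returns a unit vector $y\perp\mathbf 1$ with $y^TL_Gy\le\mu_2+\varepsilon$. Let $A$ be any $O(1)$-sparse $n\times n$ matrix with singular values in $[1/\kappa,1]$, and let $\|b\|\le1$. Then $Ax=b$ can be solved to residual $\delta$ in time $n^{\alpha+o(1)}\operatorname{polylog}(\kappa/\delta)$.

These statements are reductions and give no unconditional lower bound on running time. The structural result behind them is unconditional and explicit.

**Theorem 1.3.** For every large $m$ there is a connected simple cubic graph with at most $m\,\mathcal E(m)^{O(1)}$ vertices whose second eigenvalue has multiplicity at least $m$.

Thus the multiplicity can be $N^{1-o(1)}$, and no upper bound $O(N^{1-c})$ holds, even for the smallest possible degree.

### 1.2 Related work

**General Matrices.** All eigenvalues of a dense Hermitian matrix can now be approximated in nearly matrix multiplication time [BGKS23, Sha25, Sob24]. Sparse linear systems can be solved somewhat faster than that [PV21], but we know of no subquadratic algorithm with polylogarithmic dependence on the accuracy and the condition number. Diagonal dominance alone cannot help with eigenvalues, since every matrix acquires it after a shift. The obstacle to a reduction is the sign pattern of a Laplacian.

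**Hardness of Structured Problems.** Kyng and Zhang [KZ17] showed that linear systems slightly more general than Laplacians are as hard as arbitrary ones. Theorem 1.1 is in that spirit, but concerns unweighted Laplacians themselves. Musco et al. [MNSUW18] proved the hardness of computing spectral sums precisely, which involves the whole spectrum.

**Multiplicity.** In their work on equiangular lines, Jiang et al. [JTYZZ21] bounded the second eigenvalue multiplicity of connected bounded degree graphs by $O(N/\log\log N)$, and asked for its true order. For regular graphs, McKenzie, Rasmussen and Srivastava [MRS21] improved the bound to $N/\log^{1/5-o(1)}N$. Haiman, Schildkraut, Zhang and Zhao [HSZZ22] constructed examples with multiplicity of order $\sqrt{N/\log N}$. Whether $N/\operatorname{polylog}N$ is attainable is not decided here.

**Borrowed Tools.** Perturbing the multiple eigenvalue of a complete graph to prescribe a spectrum goes back to Colin de Verdière [CdV87]. Our starting graph is the collinearity graph of a Wenger graph [Wen91], whose spectrum was found by Cioabă, Lazebnik and Li [CLL14]. Lemma 3.7 applies spectral decimation [MT03] to a replacement product [RVW02]. The new steps are exact degree reduction by iterated affine planes, and the embedding of an arbitrary sparse matrix in the second eigenspace.

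### 1.3 Preliminaries

**Assumption 1.4.** The order $n$ exceeds a suitable constant, and input entries are rationals of $O(\log(n/\varepsilon))$ bits. For linear systems, read $\delta/\kappa$ for $\varepsilon$.

**Notation.** Graphs have no loops, and may have parallel edges unless called simple. We identify a symmetric matrix with its quadratic form, so $y^TL_Gy=\sum_{uv\in E}(y_u-y_v)^2$. Let $\bar y$ be the mean of the entries of $y$. We call $y$ a *$\theta$-witness* for $G$ if
$$y^TL_Gy<\theta\,\|y-\bar y\mathbf 1\|^2 .$$
A $\theta$-witness exists exactly when $\mu_2(G)<\theta$. Adding a constant to a witness gives a witness.

**Fact 1.5.** Let $Q(x,z)$ be a quadratic form with $Q(0,z)$ positive definite. Then the Schur complement $S(x)=\min_zQ(x,z)$ has the same nullity and the same number of negative eigenvalues as $Q$.

We say that $S$ is obtained by *eliminating* $z$. We use one further known result.

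**Theorem 1.6** (Tropp [Tro08]; in this form [CD12]). There is a constant $c>0$ with the following property. Let $\Psi$ have full row rank and $p$ unit columns, whose pairwise inner products are at most $c/\log p$ in absolute value. Let $s\le cp/(\|\Psi\|^2\log p)$. Then with probability $1-O(1/p)$, a uniformly random set of $s$ columns has a Gram matrix with all eigenvalues in $[1/2,3/2]$.

## 2 The basic reduction

If dense graphs are allowed, the reduction is short. Given symmetric $M\in[-1,1]^{n\times n}$, put
$$\hat M=\begin{pmatrix}M&-M\\-M&M\end{pmatrix}.$$

**Proposition 2.1.** The matrix $L_{K_{2n}}+\hat M$ is the Laplacian of a weighted graph with Fiedler value $2n+2\min\{0,\lambda_{\min}(M)\}$.

*Proof.* Its rows sum to zero, and its off-diagonal entries are at most $-1+1=0$. On $\mathbf 1^\perp$ the matrix $L_{K_{2n}}$ equals $2nI$. The eigenvalues of $\hat M$ are those of $2M$ together with $n$ zeros. ∎

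The complete graph plays two roles here. Its edges absorb the entries of $\hat M$ that have the wrong sign, and its second eigenspace has room for every test vector. A spectral sparsifier cannot replace it, because the error of the sparsifier would split that eigenspace and swamp $\lambda_{\min}(M)$. We need a sparse graph in which both properties hold exactly.

## 3 Sparsifying the reduction

The main idea is to let low degree polynomials supply the eigenspace. Let $k\ge2$, let $q\ge4k^2$ be a power of two, and put
$$X=\mathbb F_q^{k+1},\qquad v_t=(1,t,\dots,t^k)\quad(t\in\mathbb F_q).$$
The *host graph* $H$ on $X$ joins $x$ to $x+av_t$ for all $t$ and all $a\ne0$. It is simple and has degree $q(q-1)$.

Identify $f\in\mathbb F_q^{k+1}$ with the polynomial $\sum_i f_it^i$, so that $\langle f,v_t\rangle=f(t)$. Let $\chi_f(x)=(-1)^{\operatorname{Tr}\langle f,x\rangle}$, where $\operatorname{Tr}:\mathbb F_q\to\mathbb F_2$ is the trace.

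**Lemma 3.1.** We have $\mu_2(H)=q(q-k)$. Its eigenspace $W$ is spanned by the $\chi_f$ for which $f\ne0$ has $k$ distinct roots in $\mathbb F_q$, and $\dim W\ge|X|/(2\,k!)$.

*Proof.* The characters $\chi_f$ form an orthogonal basis. The eigenvalue of $\chi_f$ is
$$\sum_t\sum_a\left(1-(-1)^{\operatorname{Tr}(af(t))}\right)=q\cdot\#\{t:f(t)\ne0\}.$$
A nonzero $f$ has at most $k$ roots. Exactly $(q-1)\binom qk$ of them have $k$ roots, and this is at least $q^{k+1}/(2\,k!)$ since $q\ge4k^2$. ∎

Given a large integer $s$, we choose
$$k=\left\lfloor\sqrt{\log s/\log\log s}\right\rfloor,\qquad q=\text{the least power of two with }q^k\ge s. \tag{1}$$
Then $\log k!\le k\log k\le\frac12\log\mathcal E(s)\le\frac12\log q$ and $q^k<2^ks$. Hence
$$k!\le\sqrt q,\qquad \mathcal E(s)\le q\le\mathcal E(s)^{O(1)},\qquad sq\le|X|\le s\,\mathcal E(s)^{O(1)}. \tag{2}$$

Let $h=v_0=(1,0,\dots,0)$. The edges $\{x,x+h\}$ form a perfect matching of $H$, and we call them *pairs*.

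> **Algorithm 3.2 (Reduction to a cubic graph).**
>
> **Input:** A $d$-sparse symmetric matrix $M$ and an error parameter $\varepsilon$.
>
> **Output:** A cubic graph $G$ and a threshold $\theta$.
>
> 1. Replace $M$ by an integer matrix $M'$ with absolute row sums at most $B=O(d)$ (Lemma 3.4).
> 2. Replace $M'$ by a form $F=\sum_e w_e(y_u-y_v)^2$ with integer weights, whose negative edges form a matching (Lemma 3.5). Let $s\ge n$ be the bound on its number of variables given by these lemmas.
> 3. Build $H$ with the parameters (1), and choose $s$ pairs uniformly at random. Place each negative edge of $F$ on its own chosen pair. Place each other variable on a point of its own chosen pair.
> 4. Let $G_1$ be the graph with Laplacian $2B\,L_H+F$, and put $\theta_1=2Bq(q-k)$.
> 5. Apply Proposition 3.8 to $G_1$ with $\Delta=2Bq^2$. Output the resulting cubic graph $G$, and $\theta=\Phi(\theta_1)$.

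**Discussion.** Step 3 ensures that any values on the chosen pairs extend to a second eigenvector of $H$. A negative direction of $F$ therefore lowers the Fiedler value. Step 4 deletes only edges that $H$ provides. The graph $G_1$ has small but unbounded degree, and step 5 reduces the degree to three while moving the low eigenvalues by a known function.

### 3.1 Analysis

We begin with the extension property.

**Lemma 3.3.** Choose $k,q$ by (1), and let $T\subset X$ be the union of $s$ uniformly random pairs. With probability $1-O(1/s)$, every $z\in\mathbb R^T$ is the restriction of some $w\in W$ with $\|w\|^2\le8\,k!\,\|z\|^2$.

*Proof.* For a $k$-subset $S\subset\mathbb F_q^*$, let $f_S=\prod_{\tau\in S}(1+t/\tau)$, so that $\langle f_S,h\rangle=1$. For $b\in\{0,1\}$, let
$$\Lambda_b=\{af_S:\ a\ne0,\ \operatorname{Tr}a=b,\ |S|=k\}.$$
For $f\in\Lambda_b$ we have $\chi_f\in W$ and $\chi_f(x+h)=(-1)^b\chi_f(x)$. Also
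$$|\Lambda_b|\ge(q/2-1)\binom{q-1}{k}\ge\frac{|X|}{8\,k!}.$$

Let $Y$ contain one point of each pair. Let $\Psi_b$ be the $\Lambda_b\times Y$ matrix with entries $\chi_f(x)/\sqrt{|\Lambda_b|}$. Its columns are unit vectors. Its rows are orthogonal, because the product of two distinct characters from $\Lambda_b$ is nontrivial and is constant on pairs. Hence $|Y|/\|\Psi_b\|^2=|\Lambda_b|$.

Take distinct $x,x'\in Y$ and put $u=x+x'\notin\{0,h\}$. The inner product of their columns is the average over $S$ and $a$ of $(-1)^{\operatorname{Tr}(a\gamma_S)}$, where $\gamma_S=\langle f_S,u\rangle$. There are two cases.

- If $\gamma_S\notin\{0,1\}$, then $a\mapsto\operatorname{Tr}(a\gamma_S)$ is balanced on $\{\operatorname{Tr}a=b\}$. As only $a=0$ is omitted, the average over $a$ has absolute value at most $4/q$.
- If $\gamma_S\in\{0,1\}$, then $\langle f_S,u'\rangle=0$ for $u'=u$ or $u'=u+h$, both of which are nonzero. Now $\langle f_S,u'\rangle$ is a nontrivial combination of the elementary symmetric polynomials in the $k$ numbers $1/\tau$. By the Schwartz–Zippel lemma it vanishes at a uniform point of $\mathbb F_q^k$ with probability at most $k/q$. Such a point has distinct nonzero coordinates with probability at least $1/2$. So this case covers at most a fraction $4k/q$ of the sets $S$.

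The inner products are therefore at most $6k/q$ in absolute value. By (2), for large $s$ this is at most $c/\log|Y|$, and $s\le c|\Lambda_b|/\log|Y|$. By Theorem 1.6, with probability $1-O(1/s)$ the columns indexed by $T\cap Y$ have Gram matrix $\succeq I/2$ for both values of $b$.

Split $z$ into its even and odd parts under translation by $h$, and let $z_0,z_1$ be their restrictions to $T\cap Y$. Then $\|z\|^2=2\|z_0\|^2+2\|z_1\|^2$. There is $\alpha_b$ with $\|\alpha_b\|^2\le2\|z_b\|^2$ such that $\Psi_b^T\alpha_b$ agrees with $z_b$ on $T\cap Y$. The function
$$w_b=|\Lambda_b|^{-1/2}\sum_{f\in\Lambda_b}\alpha_b(f)\chi_f$$
has $\|w_b\|^2=|X|\,\|\alpha_b\|^2/|\Lambda_b|\le16\,k!\,\|z_b\|^2$. Take the orthogonal sum $w=w_0+w_1$. ∎

Next we prepare the input. Continued fractions trade the bits of an entry for a short, well conditioned path.

**Lemma 3.4.** From $M$ and $\varepsilon$ one can compute a symmetric integer matrix $M'$ of order $n'=O(nd\log(d/\varepsilon))$, with absolute row sums at most $B=O(d)$, whose variables include those of $M$. A vector on which $M'$ is negative restricts to one on which $M$ is negative. If $\lambda_{\min}(M)\le-\varepsilon$, then $\lambda_{\min}(M')\le-\varepsilon/(20d)$.

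*Proof.* Write
$$x^TMx=\sum_{i<j,\ M_{ij}\ne0}M_{ij}(x_i+x_j)^2+\sum_i\Big(M_{ii}-\sum_{j\ne i}M_{ij}\Big)x_i^2 .$$
This is a sum of terms $\gamma\xi^2$, in which the linear forms $\xi$ satisfy $\sum\xi^2\le3d\|x\|^2$.

Fix one term. Write $\gamma=c_0-g_1$ with $c_0$ an integer and $g_1\in[5/4,9/4)$. In the same way write $25/g_j=c_j-g_{j+1}$ for $j=1,\dots,\ell$, where $\ell=\lceil\log_4(14d/\varepsilon)\rceil$. Then $13\le c_j\le22$ for $j\ge1$.

Define $\tilde g_{\ell+1}=0$ and $\tilde g_j=25/(c_j-\tilde g_{j+1})$. All denominators exceed $10$, so
$$0\le g_j-\tilde g_j\le(g_{j+1}-\tilde g_{j+1})/4,\qquad\text{and}\qquad 0\le g_1-\tilde g_1\le\varepsilon/(6d).$$
Let $K$ be tridiagonal with diagonal $c_1,\dots,c_\ell$ and off-diagonal entries $5$. Then $K\succeq3I$ and $25(K^{-1})_{11}=\tilde g_1$. With new variables $z\in\mathbb R^\ell$, replace $\gamma\xi^2$ by
$$c_0\xi^2+10\,\xi z_1+z^TKz .$$
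Its minimum over $z$ is $(c_0-\tilde g_1)\xi^2$, and the minimizer has $\|z\|^2\le3\xi^2$.

Doing this for all terms defines $M'$. The row sums are $O(d)$, because $|c_0|\le3$ for the terms with $i<j$ and $|c_0|\le d+3$ for the others. Eliminating the new variables gives a matrix between $M$ and $M+(\varepsilon/2)I$. The minimizing extension of $x$ has squared norm at most $10d\|x\|^2$. Both claims follow. ∎

**Lemma 3.5.** From $M'$ one can compute a form $F=\sum_ew_e(y_u-y_v)^2$ with integer weights and $O(n'B)$ variables. The edges of negative weight form a matching and have $|w_e|\le B$. The total positive weight at each variable is at most $8B$.

A vector on which $F$ is negative yields one on which $M'$ is negative. If $\lambda_{\min}(M')\le-\varepsilon'<0$, then $F(z)\le-\varepsilon'\|z\|^2/(3B)$ for some $z\ne0$.

*Proof.* The doubled form $\hat M'(x,x')=(x-x')^TM'(x-x')$ has zero row sums. It therefore equals $\sum_e\omega_e(y_u-y_v)^2$ with integers $|\omega_e|\le B$, and $\sum_{e\ni u}|\omega_e|\le2B$ for each $u$.

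Give each edge with $\omega_e>0$ the weight $2\omega_e$. For an edge $uv$ with $\omega_e=-\omega<0$, use two new variables and the form
$$4\omega(y_u-y_a)^2-\omega(y_a-y_b)^2+4\omega(y_b-y_v)^2 .$$
This is positive definite in $(y_a,y_b)$. Its minimum is $-2\omega(y_u-y_v)^2$, attained at $y_a=(3y_u-y_v)/2$ and $y_b=(3y_v-y_u)/2$.

So eliminating the new variables from $F$ gives $2\hat M'$, and $F<0$ implies that $M'$ is negative on $x-x'$. At the minimizer, $y_a^2+y_b^2\le4(y_u^2+y_v^2)$. Hence the minimizing extension $z$ of $y$ has $\|z\|^2\le9B\|y\|^2$. If $x$ is a bottom eigenvector of $M'$ and $y=(x,-x)$, then $F(z)\le-4\varepsilon'\|y\|^2$. ∎

It remains to reduce the degree without splitting any low eigenvalue.

**Definition 3.6.** A *gadget* is a connected simple graph $J$ with $D$ distinguished vertices, called *ports*, and a group of automorphisms that preserves the set of ports and acts 2-transitively on it. If $G$ has maximum degree at most $D$, we form $G\circ J$ as follows. Take a copy of $J$ for each vertex of $G$. For each edge $uv$, join an unused port of the copy of $u$ to an unused port of the copy of $v$.

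The graph $G\circ J$ is simple, and it is connected if $G$ is.

Let $\mu\ge0$ be such that $L_J-\mu I$ is positive definite on the non-ports. Eliminating the non-ports gives a matrix that commutes with a 2-transitive group, so it has the form
$$a(\mu)(I-P)-b(\mu)P,\qquad P=\mathbf 1\mathbf 1^T/D .$$
Testing the all-ones vector of $J$ shows that $b(\mu)\ge0$. Call $\mu$ *admissible* if also $a(\mu)>0$, and put
$$\varphi(\mu)=\frac{D\,b(\mu)\,(a(\mu)+2)}{a(\mu)+b(\mu)} .$$

**Lemma 3.7 (Main Technical Lemma).** Let $\mu$ be admissible. Then $L_{G\circ J}-\mu I$ and $L_G-\varphi(\mu)I$ have the same nullity and the same number of negative eigenvalues. Averaging a $\mu$-witness for $G\circ J$ over the ports of each copy gives a $\varphi(\mu)$-witness for $G$.

*Proof.* Let $U$ be the isometry that sends $x\in\mathbb R^{V(G)}$ to the vector equal to $x_v/\sqrt D$ on the ports of copy $v$. The edges between copies form a matching on the ports. Their Laplacian is therefore $2\Pi$ for an orthogonal projection $\Pi$, and $U^T(2\Pi)U=L_G/D$.

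Eliminating all non-ports from $L_{G\circ J}-\mu I$ gives
$$S=R-(a+b)UU^T,\qquad R=aI+2\Pi\succ0 .$$
Both diagonal blocks of
$$\begin{pmatrix}R&U\\U^T&I/(a+b)\end{pmatrix}$$
are positive definite, and one of its Schur complements is $S$. Since $R^{-1}=I/a-2\Pi/(a(a+2))$, the other is
$$\frac{I}{a+b}-U^TR^{-1}U=\frac{L_G-\varphi(\mu)I}{D\,a\,(a+2)} . \tag{3}$$
Fact 1.5 gives the first claim.

Now take a $\mu$-witness, and shift it by a constant so that its restriction $y$ to the ports has mean zero. The form $L_{G\circ J}-\mu I$ is negative on the shifted vector, so $y^TSy<0$. With $x=U^Ty\perp\mathbf 1$, this reads $y^TRy<(a+b)\|x\|^2$, and in particular $x\ne0$. By Cauchy–Schwarz,
$$\|x\|^4=\langle y,Ux\rangle^2\le(y^TRy)\,(x^TU^TR^{-1}Ux)<(a+b)\|x\|^2\,x^TU^TR^{-1}Ux .$$
So the matrix (3) is negative on $x$. ∎

**Proposition 3.8.** For every $\Delta\ge2$ there is an increasing function $\Phi$ on $[0,\Delta]$, with $\Phi(0)=0$ and $\Phi'\ge\Delta^{-O(1)}$, such that the following holds. From a connected graph $G$ with $N$ vertices and maximum degree at most $\Delta$, one can construct a connected simple cubic graph $G^*$ with at most $N\Delta^{O(1)}$ vertices, in time nearly linear in this bound. For all $\theta\in[0,\Delta]$:

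1. $L_{G^*}-\Phi(\theta)I$ and $L_G-\theta I$ have the same nullity and the same number of negative eigenvalues.
2. A $\Phi(\theta)$-witness for $G^*$ yields a $\theta$-witness for $G$ by averaging.

Moreover, $b$ bits of $\Phi(\theta)$ can be computed in time $\operatorname{poly}(b,\log\Delta)$.

*Proof.* We reduce the degree in three stages.

*Affine planes.* For $r=2^j\ge4$, let $J_r$ be the point–line incidence graph of the plane $\mathbb F_r^2$, with the $D=r^2$ points as ports. The affine group makes it a gadget. The graph $G\circ J_r$ has maximum degree at most $r+2$, and at most $3r^2$ times as many vertices as $G$.

Each line has $r$ points, each point is on $r+1$ lines, and two points share exactly one line. Eliminating the lines therefore gives $(r+1-\mu)I-(r^2P+rI)/(r-\mu)$. Hence
$$a=r+1-\mu-\frac r{r-\mu},\qquad a+b=\frac{r^2}{r-\mu},\qquad \varphi(\mu)=\mu(2r+1-\mu)(a+2).$$
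For $\mu\in[0,1]$ we have $r-4/3\le a\le r$ and $-3/2\le a'\le0$. So all such $\mu$ are admissible, and
$$r^2\le(2r-1)(r+2/3)-3r\le\varphi'(\mu)\le(2r+1)(r+2)\le4r^2 .$$
Thus $\varphi^{-1}$ maps $[0,r^2]$ into $[0,1]$, with derivative between $1/(4r^2)$ and $1/r^2$.

Start with the least $j\ge2$ such that $4^j\ge\Delta$. After using $J_{2^j}$, continue with $j'=\lfloor j/2\rfloor+1$, which is allowed since $4^{j'}\ge2^j+2$. The quantity $j-2$ at least halves in each step. By the time $j=2$ has been used, the exponents sum to $O(\log\Delta)$. So the total growth in size, and the total loss in the derivative, are $\Delta^{O(1)}$.

The maximum degree is now at most $6$. A constant number of further steps with $r=4$ keeps this bound and shrinks the image of $[0,\Delta]$ into $[0,\eta]$, for any constant $\eta\in(0,1]$ we wish.

*Regularization.* Take two copies of the current graph, with Laplacian $L$, and join the two copies of each vertex $v$ by $9-\deg v\ge3$ parallel edges. The result is 9-regular. Its Laplacian acts as $L$ on symmetric vectors and is $\succeq6I$ on antisymmetric ones. So the eigenvalues in $[0,1]$ are unchanged. The symmetric part of a witness, for a threshold at most $1$, is again a witness.

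*The last gadget.* The cyclic group $\mathbb F_9^*$ has subgroups $\{\pm1\}\subset Q$, where $|Q|=4$. For each $i\in\mathbb F_9$, take a port $i$, a vertex $(i,A)$ for each of the two cosets $A$ of $Q$, and a vertex $(i,E)$ for each of the four cosets $E$ of $\{\pm1\}$. Add the edges
$$i\sim(i,A),\qquad (i,A)\sim(i,E)\ \text{ if }E\subset A,\qquad (i,E)\sim(i+e,E)\ \text{ for }e\in E .$$
This graph $J$ is connected and has 63 vertices. Its ports have degree 2 and all other vertices have degree 3. The maps $i\mapsto\lambda i+\nu$, which multiply the cosets by $\lambda$, are automorphisms and act 2-transitively on the ports. Composing the 9-regular graph with $J$ gives the cubic graph $G^*$.

For this fixed gadget, $a$ and $b$ are rational functions that are regular at $0$. Connectivity gives $a(0)>0$. The constant vector spans the kernel of $L_J$, so $-9b(\mu)=-63\mu+O(\mu^2)$. Hence $\varphi(0)=0$ and $\varphi'(0)>0$. There is thus a constant $\mu_0>0$ such that all of $[0,\mu_0]$ is admissible and $\varphi'$ lies between positive constants there. Take $\eta\le\varphi(\mu_0)$.

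Let $\Phi$ be the composition of the functions $\varphi^{-1}$. Claims 1 and 2 follow from Lemma 3.7. Each inverse has bounded derivative and can be evaluated by bisection. ∎

**Putting it together.**

*Proof of Theorem 1.3.* Take the host with parameters (1) for $s=m$. By Lemma 3.1 and (2), its Fiedler value has multiplicity at least $mq/(2\sqrt q)\ge m$. Apply Proposition 3.8 with $\Delta=q^2$ and $\theta=q(q-k)$. The resulting cubic graph has one eigenvalue below $\Phi(\theta)$ and at least $m$ equal to it. It has at most $|X|\,q^{O(1)}\le m\,\mathcal E(m)^{O(1)}$ vertices. ∎

*Proof of Theorem 1.1.* We analyze Algorithm 3.2. Here $s=O(nd^2\log(d/\varepsilon))$. By (2), each of $|X|/n$, $q$, $k!$ and $B$ is at most $(d\log(1/\varepsilon)\,\mathcal E(n))^{O(1)}$. This gives the bounds on size and time.

Each negative edge of $F$ lies on an edge of $H$ and removes at most $B$ of its $2B$ copies. So $G_1$ is a graph, with maximum degree at most $2Bq(q-1)+8B\le\Delta$. It contains $B$ copies of $H$, so $\mu_2(G_1)\ge\theta_1/2$. Hence $\mu_2(G)\ge\Phi(\theta_1/2)\ge1/\Gamma$.

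A $\theta$-witness for $G$ yields a $\theta_1$-witness $y$ for $G_1$. By Lemma 3.1,
$$2B\,y^TL_Hy+F(y)<\theta_1\|y-\bar y\mathbf 1\|^2\le2B\,y^TL_Hy .$$
So $F(y)<0$, and Lemmas 3.5 and 3.4 give $x$ with $x^TMx<0$. This proves item 3, and item 1 follows from it.

Finally let $\lambda_{\min}(M)\le-\varepsilon$. The same lemmas give $z\ne0$ with $F(z)\le-\varepsilon\|z\|^2/(60dB)$. Set $z$ to zero on the unused points of $T$, and extend it to $w\in W$ by Lemma 3.3. Then $w\perp\mathbf 1$, and
$$\mu_2(G_1)\le\theta_1+\frac{F(z)}{\|w\|^2}\le\theta_1-\frac{\varepsilon}{480\,dB\,k!}.$$
Since $\mu_2(G)=\Phi(\mu_2(G_1))$ and $\Phi'\ge\Delta^{-O(1)}$, item 2 follows. ∎

### 3.2 Computing eigenvalues and solving linear systems

Long rows can be removed at a polynomial cost in accuracy.

**Lemma 3.9.** Let $M\in[-1,1]^{n\times n}$ be symmetric with at most $m$ nonzero entries, $m\ge n$. One can compute a 4-sparse symmetric $M_1$ of order at most $2m$, with entries in $[-1,1]$, such that:

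1. A vector on which $M_1$ is negative yields $x$ with $x^TMx<\varepsilon\|x\|^2$.
2. If $\lambda_{\min}(M)\le-\varepsilon$, then $\lambda_{\min}(M_1)\le-\varepsilon^2/(7n^4)$.

*Proof.* Make a copy $y_{ij}$ of $x_i$ whenever $M_{ij}\ne0$ or $i=j$. The form $M_0=\sum M_{ij}y_{ij}y_{ji}$ has norm at most $1$. Join the copies of each variable in a path, and let $L$ be the Laplacian of these paths. Put $\rho=\lceil2n^3/\varepsilon\rceil$ and $M_1=(M_0+\rho L)/(2\rho+1)$.

Write $y=\tilde x+z$, where $\tilde x$ is constant on path $i$ with the average value $x_i$. Then $\|\tilde x\|^2\le n\|x\|^2$ and $z^TLz\ge\|z\|^2/n^2$. Hence
$$y^T(M_0+\rho L)y\ \ge\ x^TMx-2\|\tilde x\|\|z\|+(2n/\varepsilon-1)\|z\|^2\ \ge\ x^TMx-\varepsilon\|x\|^2 .$$
This gives item 1. For item 2, take $z=0$ and let $x$ be a bottom eigenvector of $M$. ∎

*Proof of Corollary 1.2.* For item 1, let $A$ be $d$-sparse and bisect on $\tau\in[-d,d]$. Apply Theorem 1.1 to $(\tau I-A)/(2d)$ with error $\varepsilon/(4d)$. Estimating $\mu_2(G)$ and $\theta$ to a fifth of the guaranteed gap distinguishes $\lambda_{\max}(A)\le\tau$ from $\lambda_{\max}(A)\ge\tau+\varepsilon/2$.

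There are $O(\log(d/\varepsilon))$ tests, and $\Gamma=n^{o(1)}\operatorname{polylog}(1/\varepsilon)$. One random choice of pairs serves all the tests. If the Fiedler algorithm is randomized, we amplify it by taking medians.

For item 2, apply Lemma 3.9 before each test. The accuracy becomes $\operatorname{poly}(\varepsilon/m)$, which costs only logarithmic factors when $\beta=0$.

For the converse, let $G$ be cubic with $N$ vertices, and for $\mu\in[0,6]$ consider the $O(1)$-sparse form
$$x^T(L_G-\mu I)x+6\sum_{i=1}^N(y_i-y_{i-1}-x_i)^2,\qquad y_0=y_N=0 .$$
Eliminating $y$ gives $L_G-\mu I+(6/N)\mathbf 1\mathbf 1^T$, whose least eigenvalue is $\mu_2-\mu$. The minimizer has $\|y\|\le N\|x\|$. So the form is positive semidefinite if $\mu\le\mu_2$, and it has an eigenvalue at most $-\varepsilon/(1+N^2)$ if $\mu\ge\mu_2+\varepsilon$. Bisection on $\mu$ finishes the proof of item 2.

For item 3, let $\delta\le1$ and put $Z=[A,\,-b]$, $\tau=\delta/(8\kappa)$ and $M=Z^TZ-\tau^2I$. This matrix has $O(n)$ nonzero entries, all in $[-1,1]$, and $\lambda_{\min}(M)=-\tau^2$. Apply Lemma 3.9 with $\varepsilon=\tau^2$, and then Theorem 1.1. An approximate Fiedler vector with error half the guaranteed gap is a $\theta$-witness. It yields a vector $(z,t)$, which we may regard as a unit vector, with $\|Az-tb\|<2\tau$. Then
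$$1\le\|z\|+|t|\le\kappa(|t|+2\tau)+|t| ,$$
so $|t|\ge1/(4\kappa)$. Therefore $\|A(z/t)-b\|\le8\kappa\tau=\delta$. ∎

## References

[AJSS19] A. Ahmadinejad, A. Jambulapati, A. Saberi, A. Sidford. Perron–Frobenius theory in nearly linear time: positive eigenvectors, M-matrices, graph kernels, and other applications. SODA 2019.

[BGKS23] J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. Found. Comput. Math., 2023.

[CD12] S. Chrétien, S. Darses. Invertibility of random submatrices via tail-decoupling and a matrix Chernoff inequality. Statist. Probab. Lett. 82, 2012.

[CdV87] Y. Colin de Verdière. Construction de laplaciens dont une partie finie du spectre est donnée. Ann. Sci. Éc. Norm. Supér. 20, 1987.

[CLL14] S. Cioabă, F. Lazebnik, W. Li. On the spectrum of Wenger graphs. J. Combin. Theory Ser. B 107, 2014.

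[HSZZ22] M. Haiman, C. Schildkraut, S. Zhang, Y. Zhao. Graphs with high second eigenvalue multiplicity. Bull. Lond. Math. Soc. 54, 2022.

[JTYZZ21] Z. Jiang, J. Tidor, Y. Yao, S. Zhang, Y. Zhao. Equiangular lines with a fixed angle. Ann. of Math. 194, 2021.

[KW92] J. Kuczyński, H. Woźniakowski. Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. SIAM J. Matrix Anal. Appl. 13, 1992.

[KZ17] R. Kyng, P. Zhang. Hardness results for structured linear systems. FOCS 2017.

[LV16] A. Louis, S. Vempala. Accelerated Newton iteration: roots of black box polynomials and matrix eigenvalues. FOCS 2016; arXiv:1511.03186.

[MNSUW18] C. Musco, P. Netrapalli, A. Sidford, S. Ubaru, D. Woodruff. Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. ITCS 2018.

[MRS21] T. McKenzie, P. Rasmussen, N. Srivastava. Support of closed walks and second eigenvalue multiplicity of graphs. STOC 2021.

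[MT03] L. Malozemov, A. Teplyaev. Self-similarity, operators and dynamics. Math. Phys. Anal. Geom. 6, 2003.

[PV21] R. Peng, S. Vempala. Solving sparse linear systems faster than matrix multiplication. SODA 2021.

[RVW02] O. Reingold, S. Vadhan, A. Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. Ann. of Math. 155, 2002.

[Sha25] R. Shah. Hermitian diagonalization and its discontents. SODA 2025.

[Sob24] A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. arXiv:2410.21550.

[ST14] D. Spielman, S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. SIAM J. Matrix Anal. Appl. 35, 2014.

[Tro08] J. Tropp. Norms of random submatrices and sparse approximation. C. R. Math. Acad. Sci. Paris 346, 2008.

[Wen91] R. Wenger. Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s. J. Combin. Theory Ser. B 52, 1991.
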